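\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\sA}{\mathsf A}
\newcommand{\bb}{\mathbf b}
\newcommand{\Mb}{\overline M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Bun}{Bun}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
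\newtheorem{example}[lemma]{Example}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Relations on stable map spaces of flag varieties]{Complete relations on genus zero stable map spaces of flag varieties of all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all the relations in the rational cohomology and Chow rings of $\Mb_{0,n}(G/P,\beta)$, for every semisimple group $G$, every parabolic subgroup $P$, and all $n$ and $\beta$. Besides one universal relation and the relations of Borel, they consist of a new family, obtained from stable maps to Bott--Samelson varieties in classes which are not effective.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X=G/P$ be a flag variety. The stacks $\Mb_{0,n}(X,\beta)$ are smooth and proper, and the enumerative geometry of rational curves on $X$ takes place in their cohomology rings. When $X$ is a point, the boundary strata span these rings and the cross-ratio accounts for all relations (\cite{keel}, \cite{KM}). For projective spaces, Behrend and O'Halloran treated low degrees \cite{BO}, and A.~M.~Musta\c t\u a and A.~Musta\c t\u a found presentations in all degrees (\cite{MM1}, \cite{MM2}, \cite{MM3}). Their relations are of two kinds: universal ones, which hold for any target, and those induced by the relations of $H^*(X)$. Oprea proved that the cohomology is tautological for the flag varieties of $SL_n$ \cite{O1}. He also found the relations among divisors for those targets, and studied codimension two for Grassmannians \cite{O2}.

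Here we solve the presentation problem for all $G/P$, including the orthogonal and exceptional types, by an argument which does not depend on the type. The ring $H^*(\Mb_{0,n}(X,\beta))$ is spanned by trees decorated with kappa classes. We prove that every linear relation among these trees is obtained by inserting, at a vertex, the universal relation of \cite{MM3}, a Weyl invariant, or a \emph{Bott--Samelson relation} (Theorem \ref{main}). For $G/B$ the new relations are given by a finite sum over trees, written in terms of the Cartan matrix (Proposition \ref{formula}). For other $P$ we define them as virtual classes, and make the answer explicit by an embedding into the ring for $G/B$ (Corollary \ref{parabolic}). Our list of relations is not minimal.

The third family cannot be left out: the two kinds of relations which suffice for projective spaces fail in codimension two for $G_2/B$ (Example \ref{G2}). For complete flag varieties we also describe what they miss. It is exactly the equivariant torsion (Theorem \ref{torsion}).

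The new relations arise as follows. A map to $G/P$ is a $P$-bundle whose induced $G$-bundle is trivialized. A $G$-bundle is nontrivial as soon as it has a Borel reduction whose degree is not effective. We look for such a reduction by changing a given one along one simple root at a time, that is, by taking a section of a bundle of Bott--Samelson varieties. The virtual count of these sections vanishes on the space of stable maps. Still, it has a nontrivial tautological expression, because the Bott--Samelson variety deforms to a toric variety with more effective curve classes.

The main point is that these relations are complete. This rests on a descent. A nonzero effective degree pairs positively with some simple root. The reduction is then a moving section of a ruled surface, and we replace it by a minimal section. The degree drops, and the old reductions which lead to a given new one form an open set of a linear system. In this way the locus of nontrivial $G$-bundles, which may be very singular, is covered by towers of open subsets of projective bundles (Proposition \ref{descent}).

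Several of our tools are borrowed. Finding relations on the unstable locus of a stack of bundles goes back to Mumford, Atiyah--Bott and Kirwan (\cite{AB}, \cite{kirwan}). Changing a Borel reduction inside a minimal parabolic subgroup is a device of reduction theory (\cite{harder}, \cite{DS}). The toric degeneration is due to Grossberg and Karshon (\cite{GK}, \cite{pasquier}). Section 2 follows the method of Getzler \cite{getzler} and of Bae and Schmitt \cite{BS}, who treat curves without bundles, and uses a version of Bae's strata algebra \cite{bae}.

\section{A descent for Borel reductions}

\subsection{} We work over $\mathbb C$ with rational coefficients, and grade algebraic classes by complex codimension. Let $G$ be semisimple and simply connected, with Weyl group $W$. Fix $T\subset B\subset P$, where $B$ contains the negative root groups. Let $P_j\supset B$ be the minimal parabolic subgroup of the simple root $\alpha_j$, and $\Phi_P^+$ the set of positive roots of the Levi factor of $P$. Let $\Lambda$ be the coroot lattice and $\Lambda^+$ the monoid generated by the simple coroots. The \emph{height} of $\sum d_j\alpha_j^\vee$ is $\sum d_j$.

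A $B$-bundle $E$ on a proper curve gives a line bundle $E(\lambda)$ for each weight $\lambda$. Its degree $\delta\in\Lambda$ is defined by $\deg E(\lambda)=\la\lambda,\delta\ra$. Likewise the degree of a $P$-bundle lies in the quotient $H_2(G/P,\ZZ)$ of $\Lambda$. It is \emph{effective} if it comes from $\Lambda^+$. Let $S$ be the symmetric algebra of the weights, so that $S_P=S^{W_P}$ is the ring of characteristic classes of $P$-bundles.

For a family $\pi:\cC\to Y$ of prestable genus zero curves and a class $u$ on $\cC$, we write
$$\omega=c_1(\omega_\pi),\qquad \kappa(u)=\pi_*u,\qquad \tau(u)=-\tfrac12\kappa(\omega u).$$

\begin{definition}
Let $N$ be a finite set and $\beta$ an effective degree, with $|N|\geq3$ if $\beta=0$. The stack $\fB=\fB_{N,\beta}$ parametrizes $N$-pointed prestable curves of genus zero with a $P$-bundle $E$ of degree $\beta$, such that:
\begin{enumerate}
\item the degree of $E$ on each component is effective;
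\item each component of degree zero has at least three special points, and $E$ is trivial on it.
\end{enumerate}
Let $\Theta\subset\fB$ be the locus where $E\times^PG$ is not trivial.
\end{definition}

Triviality of a bundle is an open condition in genus zero, since $H^1(\cO)=0$. So $\fB$ is open in the stack of all prestable curves with a $P$-bundle, and it is smooth over the stack of prestable curves. For the same reason $\Theta$ is closed, and
\begin{equation}\label{open}
\fB\setminus\Theta=[\Mb_{0,N}(G/P,\beta)/G].
\end{equation}
A superscript $\circ$ will denote the locus where the curve is smooth.

The Harder--Narasimhan types of the Levi bundle on the components exhaust $\fB$ by open quotient stacks of finite type, and the codimensions of the complements tend to infinity. In any fixed degree we may therefore replace $\fB$ by a smooth variety, a mixed space in the sense of \cite{EG}, and pull back to it every stack over $\fB$. All homology groups and virtual classes are understood in this way. Put
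$$\sA(Y)=\bigoplus_k \mathrm W_{-k}H_k^{BM}(Y),$$
the part of lowest weight in Borel--Moore homology. If $Y$ is smooth, this is the subring $\bigoplus_k\mathrm W_kH^k(Y)$ of the cohomology. We use two standard consequences of \cite[\S8.2]{deligne}. A proper surjective map induces a surjection on $\sA$. For $Z\subset Y$ closed, there is an exact sequence
\begin{equation}\label{excision}
\bigoplus_k\mathrm W_{-k}H^{BM}_{k+1}(Y\setminus Z)\to\sA(Z)\to\sA(Y)\to\sA(Y\setminus Z)\to0.
\end{equation}

Let $\fM_N^\circ$ be the stack of smooth $N$-pointed rational curves. Its cohomology is $\QQ[\tau(\omega^2)]$ if $N$ is empty, and the polynomial ring on one cotangent class if $|N|=1,2$. For $|N|\geq3$ it is the variety $M_{0,N}$. Then $H^k$ has weight $2k$, and $H^1$ is spanned by logarithmic differentials of cross-ratios.

\begin{lemma}\label{AB}
Let $Q\supset B$ be parabolic, with $S_Q=\QQ[f_1,\dots,f_r]$. The cohomology of the stack of smooth $N$-pointed rational curves with a $Q$-bundle of a given degree is the polynomial algebra over $H^*(\fM_N^\circ)$ on all the $\tau(f_a)$, and on the $\kappa(f_a)$ with $\deg f_a\geq2$. If the bundle is trivialized at one marked point, the same holds without the $\tau(f_a)$.
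\end{lemma}

\begin{proof}
For a fixed curve this is the theorem of Atiyah and Bott (\cite[\S2]{AB}, \cite{HS}), as the unipotent radical does not affect cohomology. The generators are defined in families, so the Leray--Hirsch theorem applies.
\end{proof}

\subsection{Bott--Samelson classes}
For the rest of this section $\beta\neq0$.

\begin{definition}
A \emph{chain} $\bb$ consists of indices $j_1,\dots,j_\ell$ and degrees $\beta_0,\dots,\beta_\ell\in\Lambda$, with $\ell\geq0$, such that $\beta_0$ lifts $\beta$ and $\beta_k-\beta_{k-1}\in\ZZ\alpha_{j_k}^\vee$. It is \emph{non-effective} if $\beta_\ell\notin\Lambda^+$. It is \emph{descending} if $\la\alpha,\beta_0\ra\leq0$ for all $\alpha\in\Phi_P^+$ and, for $1\leq k\leq\ell$,
$$\beta_{k-1}\in\Lambda^+,\qquad\la\alpha_{j_k},\beta_{k-1}\ra>0,\qquad-\la\alpha_{j_k},\beta_{k-1}\ra\leq\la\alpha_{j_k},\beta_k\ra\leq0 .$$
\end{definition}

The height decreases strictly along a descending chain. The word $j_1\dots j_\ell$ need not be reduced. Consider the smooth projective $P$-variety
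$$Z=P\times^BP_{j_1}\times^B\dots\times^BP_{j_\ell}/B.$$
A section of $E\times^PZ$ consists of a $B$-reduction $E_0$ of $E$ and, for each $k\geq1$, a $B$-reduction $E_k$ of $E_{k-1}\times^BP_{j_k}$. All the $E_k$ induce the same $G$-bundle as $E$.

Let $p:\fZ_\bb\to\fB$ be the stack of \emph{stable sections} with $\deg E_k=\beta_k$. Its fiber over $(C,E)$ consists of the $N$-pointed genus zero stable maps $s:C'\to E\times^PZ$ of these degrees, such that the induced map $\rho:C'\to C$ preserves the markings and $\rho_*[C']=[C]$. The map $p$ is proper and of Deligne--Mumford type. The pair $(C,E)$ is the stabilization of $(C',\rho^*E)$. Hence $\fZ_\bb$ is open in the stack of sections of the $Z$-bundle over the smooth stack of all prestable curves with a $P$-bundle. The complex $R\pi_*s^*T_Z$ thus gives it a virtual class \cite{BF}, of dimension
\begin{equation}\label{vdim}
\dim\fB+\sum_{\alpha\in\Phi_P^+}(\la\alpha,\beta_0\ra+1)+\sum_{k=1}^\ell(\la\alpha_{j_k},\beta_k\ra+1).
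\end{equation}
We write $\kappa_k(f)$ and $\tau_k(f)$ for the classes on $\fZ_\bb$ formed with the curve $C'$ and the characteristic class $f(E_k)$.

\begin{definition}
Let $\theta$ be a monomial in the divisor classes $\kappa_k(\lambda\mu)$, where $0\leq k\leq\ell$ and $\lambda,\mu$ are fundamental weights. The \emph{Bott--Samelson class} of $(\bb,\theta)$ is
$$R(\bb,\theta)=p_*\big(\theta\cap[\fZ_\bb]^{vir}\big).$$
\end{definition}

If $E\times^PG$ is trivial, then $E_\ell$ comes from a map $C'\to G/B$, and its degree is effective. So \emph{for a non-effective chain the image of $p$ lies in $\Theta$}, and $R(\bb,\theta)$ is defined in $\sA(\Theta)$.

\begin{lemma}\label{tower}
Let $\bb$ be descending and non-effective. The locus $\fZ_\bb^\circ$ where $C'$ is smooth is a smooth stack of dimension \eqref{vdim}. The ring $\sA(\fZ_\bb^\circ)$ is generated over $\sA(\fM_N^\circ)$ by the classes $\kappa_k(\lambda\mu)$.
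\end{lemma}

\begin{proof}
We construct $\fZ_\bb^\circ$ backwards, starting from $E_\ell$. By Lemma \ref{AB}, the stack of pairs $(C,E_\ell)$ has its ring $\sA$ generated over $\sA(\fM_N^\circ)$ by the $\tau_\ell(\lambda)$.

Suppose that $E_\ell,\dots,E_k$ have been chosen, and put $j=j_k$. The ruled surface $E_k\times^BP_j/B$ has a section of self-intersection $-e=\la\alpha_j,\beta_k\ra\leq0$, so it is the Hirzebruch surface $\mathbb F_e$. The bundle $E_{k-1}$ corresponds to a section of self-intersection $a=\la\alpha_j,\beta_{k-1}\ra\geq e$. These sections are the irreducible members of a linear system of dimension $a+1$ with no higher cohomology. So the choices of $E_{k-1}$ form an open substack of an \'etale locally trivial $\PP^{a+1}$-bundle.

On this bundle, push forward from the universal divisor the product of $\omega$ with the vertical tangent class of the ruled surface. On each $\PP^{a+1}$ the result is $-4$ times the hyperplane class, and on the open substack it is $-2\tau_{k-1}(\alpha_j)$. By Leray--Hirsch and \eqref{excision}, this one class generates the new ring $\sA$ over the previous one. At the end of the construction, $E$ is determined by $E_0$.

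Thus $\fZ_\bb^\circ$ is smooth and the $\tau_k(\lambda)$ generate its ring $\sA$. On a family of smooth rational curves,
$$\kappa_k(\lambda\mu)=\la\lambda,\beta_k\ra\tau_k(\mu)+\la\mu,\beta_k\ra\tau_k(\lambda).$$
No $\beta_k$ is zero, so the $\tau_k(\lambda)$ lie in the span of these classes. Finally, by Riemann--Roch, $\dim\Bun_B^\delta-\la\alpha_{j_k},\delta\ra-1$ takes the same value at $\delta=\beta_{k-1}$ and at $\delta=\beta_k$, namely the dimension of the corresponding component of $\Bun_{P_{j_k}}$. Adding these equalities shows that the dimension of the tower is \eqref{vdim}.
\end{proof}

Now let $Y$ be a quotient stack of finite type, possibly singular. Suppose it carries a family of smooth pointed rational curves with a $Q$-bundle, for a parabolic $Q\supset B$. On each fiber, $B$-reductions exist. The coordinates of their degrees are bounded below on $Y$, being degrees of quotient line bundles of fixed vector bundles. Call a reduction \emph{minimal} if its degree has the least possible height on that fiber. This height is bounded above by noetherian induction, so minimal reductions have finitely many degrees. Let $p_\delta:Y_\delta\to Y$ be the stack of stable sections of degree $\delta$ of the $Q/B$-bundle.

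\begin{lemma}\label{minimal}
Let $\Sigma\subset\Lambda$ be a finite set containing the degrees of all minimal reductions. For $\delta\in\Sigma$, let $V_\delta\subset\sA(Y_\delta)$ be a subspace which restricts onto $\sA(Y_\delta^\circ)$. Then $\sum_{\delta\in\Sigma} p_{\delta*}V_\delta=\sA(Y)$.
\end{lemma}

\begin{proof}
A stable section consists of a section and of vertical components, whose degrees lie in $\Lambda^+$. So the locus $Y^{\leq m}$ where the least height is at most $m$ is the union of the images of the $p_\delta$ with $\delta\in\Sigma$ of height at most $m$. In particular it is closed.

Over $Y^m=Y^{\leq m}\setminus Y^{\leq m-1}$, a stable section of height $m$ has no vertical component of nonzero degree. By stability it has no vertical component at all. Hence the map
$$\bigsqcup_{\delta\in\Sigma\text{ of height }m}p_\delta^{-1}(Y^m)\to Y^m$$
is proper and surjective, and its source is open in $\bigsqcup Y_\delta^\circ$. The corresponding spaces $V_\delta$ therefore push forward to $\sA(Y^{\leq m})$ and restrict onto $\sA(Y^m)$. We conclude by \eqref{excision} and induction on $m$.
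\end{proof}

\begin{proposition}\label{descent}
As a module over $\sA(\fM_N^\circ)$, the group $\sA(\Theta^\circ)$ is generated by the restrictions of the classes $R(\bb,\theta)$ with $\bb$ descending and non-effective.
\end{proposition}

\begin{proof}
For a descending chain $\bb$, let $\Theta_\bb\subset\fZ_\bb$ be the preimage of $\Theta$. If $\bb'$ extends $\bb$, then forgetting the last reductions and stabilizing gives a proper map $\fZ_{\bb'}\to\fZ_\bb$. We claim that $\sA(\Theta_\bb^\circ)$ is generated by the restrictions of the push-forwards of $\theta\cap[\fZ_{\bb'}]^{vir}$, where $\bb'$ runs over the descending non-effective chains which extend or equal $\bb$.

If $\beta_\ell\notin\Lambda^+$, then $\Theta_\bb=\fZ_\bb$. By Lemma \ref{tower} the virtual class restricts to the fundamental class of $\fZ_\bb^\circ$, and the claim holds with $\bb'=\bb$.

If $\beta_\ell=0$, then $\Theta_\bb^\circ$ is empty. Indeed, a $B$-bundle of degree zero on $\PP^1$ is trivial, because $H^1(\cO)=0$.

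For the other $\beta_\ell\in\Lambda^+$ we use induction on the height. The invariant form on $\Lambda$ is positive definite, so some simple root has $a=\la\alpha_j,\beta_\ell\ra>0$. The surface $E_\ell\times^BP_j/B$ then has a section of self-intersection $a$, so it is $\mathbb F_e$ with $0\leq e\leq a$. The degree $\delta$ of a minimal reduction of $E_\ell\times^BP_j$ satisfies $\la\alpha_j,\delta\ra=-e$. Appending $(j,\delta)$ to $\bb$ thus gives a descending chain $\bb_\delta$, whose last degree has smaller height. Apply Lemma \ref{minimal} to $Y=\Theta_\bb^\circ$ and $Q=P_j$. Here $Y_\delta$ is the open part of $\Theta_{\bb_\delta}$ lying over $\fZ_\bb^\circ$, and $Y_\delta^\circ=\Theta_{\bb_\delta}^\circ$. The claim for the chains $\bb_\delta$ provides the spaces $V_\delta$, and the claim for $\bb$ follows.

Finally, apply Lemma \ref{minimal} with $Q=P$ to the open substacks of finite type of $\Theta^\circ$. The degree $\beta_0$ of a minimal reduction satisfies $\la\alpha_j,\beta_0\ra\leq0$ for every simple root in $\Phi_P^+$, since otherwise the step above would lower its height. So $(\beta_0)$ is a descending chain of length zero, and the claim again provides the $V_\delta$.
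\end{proof}

\section{The ring of decorated trees}

We now describe $\sA(\fB)$. A \emph{stable tree} $\Gamma$ has legs labeled by $N$ and an effective degree $\beta_v$ at each vertex, with $\sum\beta_v=\beta$. If $N(v)$ is the set of legs and half-edges at $v$, we require $|N(v)|\geq3$ when $\beta_v=0$. Let $\fB_\Gamma$ be the product of the stacks $\fB_v=\fB_{N(v),\beta_v}$, fibered along each edge over the classifying stack of $P$. It has smooth projections $\pr_v$ to the $\fB_v$ and a finite gluing map $\xi_\Gamma$ to $\fB$. Let $\fB_\Gamma^\circ$ be the locus where the curve at each vertex is smooth.

\begin{definition}
Let
$$\cO_N=S_P[\omega,\sigma_i:i\in N]\big/\big(\sigma_i(\sigma_i+\omega),\ \sigma_i\sigma_{i'}\text{ for }i\neq i'\big).$$
The commutative algebra $\cD_{N,\beta}$ is generated by symbols $\kappa(u)$, linear in $u\in\cO_N$. We put $\ev_i(f)=\kappa(\sigma_if)$, $\psi_i=\kappa(\sigma_i\omega)$ and $\tau(u)=-\frac12\kappa(\omega u)$, and impose the following rules:
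\begin{enumerate}
\item $\kappa(1)=0$, $\kappa(\omega)=-2$, and $\kappa(\lambda)=\la\lambda,\beta\ra$ for linear $\lambda\in S_P$;
\item $u\mapsto\kappa(\sigma_iu)$ is a unital ring homomorphism;
\item if $\beta=0$, then $\kappa(fu)=\ev_i(f)\kappa(u)$ for $f\in S_P$.
\end{enumerate}
Let $\cD_\Gamma$ be the quotient of $\bigotimes_v\cD_{N(v),\beta_v}$ by $\ev_h(f)=\ev_{h'}(f)$, for all edges $\{h,h'\}$ and all $f\in S_P$. The space of \emph{decorated trees} is the sum of coinvariants
$$\cS=\cS_{N,\beta}=\bigoplus_\Gamma(\cD_\Gamma)_{\Aut\Gamma}.$$
\end{definition}

Reading $\sigma_i$ as the class of the $i$-th section, we obtain a map $\cS\to\sA(\fB)$ which sends $[\Gamma,\gamma]$ to $\xi_{\Gamma*}\gamma$. When a vertex $v$ is expanded into a tree, a decoration pulls back by the rule $\kappa_v(u)\mapsto\sum_{v'}\kappa_{v'}(u|_{v'})$. Here $u|_{v'}$ is obtained by setting $\sigma_i=0$ for $i\notin N(v')$, and adding to $\omega$ the $\sigma_h$ of the new half-edges at $v'$. Products are given by the excess intersection formula (\cite[Appendix A]{GP2}, \cite{bae}):
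\begin{equation}\label{product}
[\Gamma_1,\gamma_1]\cdot[\Gamma_2,\gamma_2]=\sum\Big[\Gamma,\ \gamma_1\gamma_2\prod(-\psi_h-\psi_{h'})\Big].
\end{equation}
The sum is over isomorphism classes of trees $\Gamma$ with contractions to $\Gamma_1$ and $\Gamma_2$ such that no edge is contracted by both. The product is over the edges contracted by neither. A description of the linear relations is therefore a presentation of the ring.

The \emph{insertion} of $r\in\cS_{N(v),\beta_v}$ at a vertex $v$ of $[\Gamma,\gamma]$ is obtained by replacing $v$ with the decorated trees of $r$ and multiplying by the pullback of $\gamma$. Its class is $\xi_{\Gamma*}(\gamma\cdot\pr_v^*r)$.

\begin{notation}
The letter $\Delta$ runs over the stable trees with two ordered vertices $v_1,v_2$. For $u,u'\in\cO_N$ put
$$U(u,u')=2\kappa(uu')+\kappa(\omega u)\kappa(u')+\kappa(u)\kappa(\omega u')-\sum_\Delta\big[\Delta,\kappa_{v_1}(u|_{v_1})\,\kappa_{v_2}(u'|_{v_2})\big].$$
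Let $\cU\subset\cS$ be the span of all insertions of these elements.
\end{notation}

On stable map spaces, this is the decomposition of kappa classes in \cite[Theorem 2.6]{MM3}. We give a proof which is valid on $\fB$.

\begin{lemma}\label{universal}
The class of $U(u,u')$ on $\fB$ is zero.
\end{lemma}

\begin{proof}
The form $dx_1dx_2/(x_1-x_2)^2$ on $\PP^1\times\PP^1$ is invariant under $PGL_2$. It therefore defines a rational section of $\omega_\pi\boxtimes\omega_\pi$ on $\cC\times_\fB\cC$, with a double pole on the diagonal. Near a general point of a boundary divisor the curve is the conic $xy=t$, and the section is
$$\frac{x_1x_2}{(x_1-x_2)^2}\cdot\frac{dx_1}{x_1}\frac{dx_2}{x_2}.$$
Its order along $t=0$ is $1$ where the node separates the two points, and $0$ where it does not. So $\omega_1+\omega_2$ plus twice the diagonal is equivalent to the divisor of separated pairs. Multiply by $u\boxtimes u'$ and push forward to $\fB$.
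\end{proof}

Let $D(ij|kl)$ be the sum of the one-edge trees which separate $i,j$ from $k,l$. The cross-ratio relation is a special case of the lemma:
\begin{equation}\label{wdvv}
\tfrac12U(\sigma_i-\sigma_l,\sigma_j-\sigma_k)=D(ij|kl)-D(ik|jl).
\end{equation}
Let $\cK_\Gamma$ be the quotient of the algebra $\cD_\Gamma$ by the elements $U(u,u')$ at all vertices, with the sums over $\Delta$ omitted. For a single vertex we write $\cK_v$.

\begin{lemma}\label{strata}
(i) The algebra $\cK_\Gamma$ maps isomorphically onto $\sA(\fB_\Gamma^\circ)$, and
$$H^*(\fB_\Gamma^\circ)=\cK_\Gamma\otimes\bigotimes_{|N(v)|\geq3}H^*(M_{0,N(v)}).$$
(ii) If $Y\subset\fB_v^\circ$ is closed and $Y'$ is its preimage in $\fB_\Gamma^\circ$, then $\pr_v^*\sA(Y)$ generates $\sA(Y')$ over $\cD_\Gamma$.
\end{lemma}

\begin{proof}
In $\cK_v$ we have $\kappa(uu')=\tau(u)\kappa(u')+\kappa(u)\tau(u')$. Taking $u=u'=\omega$ gives $\tau(\omega)=0$. Replacing $u$ by $\omega u$ gives
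$$\tau(uu')=\tau(u)\tau(u')-\tfrac12\tau(\omega u)\kappa(u').$$
In particular $\tau(\omega u')=-2c\,\kappa(u')$, where $c=\tau(\omega^2)/4$. These identities say that
\begin{equation}\label{phi}
\phi:\cO_{N(v)}\to\cK_v[\zeta]/(\zeta^2-c),\qquad\phi(u)=\tau(u)+\kappa(u)\zeta,
\end{equation}
is a ring homomorphism. It sends $\omega$ to $-2\zeta$ and $\sigma_i$ to $\zeta-\psi_i/2$. The relations of $\cO_{N(v)}$ then give $\psi_i^2=4c$, and $\psi_i+\psi_{i'}=0$ for $i\neq i'$.

So $\cK_v$ is generated by the $\tau(f_a)$, by the $\kappa(f_a)$ with $\deg f_a\geq2$, and by one more class if $|N(v)|\leq2$. This class is $c$ if $N(v)$ is empty, and one of the $\psi_i$ otherwise. If $\beta_v=0$, the $\kappa(f_a)$ vanish by rule (3). Since $\ev_h(f)=\tau(f)-\frac12\psi_h\kappa(f)$, the edge relations eliminate the $\tau(f_a)$ at all vertices of $\Gamma$ except a chosen one, $v$.

Now build $\fB_\Gamma^\circ$ from $\fB_v^\circ$ by attaching one component at a time. Each step is a fiber bundle, whose fiber is a stack of smooth pointed curves with a bundle trivialized at the node. When the degree is zero, this fiber is just a space $M_{0,m}$. By Lemma \ref{AB} and Leray--Hirsch, $H^*(\fB_\Gamma^\circ)$ is the polynomial algebra over $\bigotimes H^*(M_{0,N(v')})$ on the generators just listed. This proves (i). The same application of Leray--Hirsch, with supports in $Y$, proves (ii).
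\end{proof}

For example, let $\lambda\in S_P$ be linear, with $d=\la\lambda,\beta_v\ra\neq0$. Then \eqref{phi} gives
\begin{equation}\label{eliminate}
\begin{aligned}
\kappa(\lambda^2)&=2d\,\tau(\lambda),&\kappa(\lambda f)&=d\,\tau(f)+\tau(\lambda)\kappa(f),\\
\kappa(\lambda^3)&=3d\,\tau(\lambda)^2+d^3c,\quad&\ev_i(\lambda)&=\tau(\lambda)-\tfrac d2\psi_i .
\end{aligned}
\end{equation}
Hence $\psi_i^2+\frac3{d^4}\kappa(\lambda^2)^2-\frac4{d^3}\kappa(\lambda^3)=0$. This is the part away from the boundary of the relation in \cite[Lemma 3.1]{MM2}.

\begin{proposition}\label{artin}
The map $\cS/\cU\to\sA(\fB)$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $\fB^{m}$ be the closed locus of curves with at least $m$ nodes. Let $\cS^m$ be spanned by the trees with at least $m$ edges, and $\cU^m$ by the insertions of the $U(u,u')$ into such trees. We show that $\cS^m/\cU^m\to\sA(\fB^m)$ is bijective, by descending induction on $m$. Both sides vanish for large $m$.

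The stack $\fB^m\setminus\fB^{m+1}$ is the disjoint union of the $[\fB_\Gamma^\circ/\Aut\Gamma]$ over the trees with $m$ edges. We compare the exact sequence
$$\cS^{m+1}/\cU^{m+1}\to\cS^m/\cU^m\to\bigoplus_\Gamma(\cK_\Gamma)_{\Aut\Gamma}\to0$$
with the sequence \eqref{excision} for $\fB^{m+1}\subset\fB^m$. The outer terms agree, by induction and Lemma \ref{strata}. It remains to show that the image of the connecting map in \eqref{excision} becomes zero in $\cS^m/\cU^m$.

By Lemma \ref{strata}(i) and weights, this image is spanned by the boundaries of the classes $\gamma\cdot d\log\chi$. Here $\gamma\in\cD_\Gamma$, and $\chi$ is a cross-ratio of four special points at a vertex $v$. Up to a constant, this boundary is $\xi_{\Gamma*}(\gamma\cap\operatorname{div}\chi)$. By \eqref{wdvv} it is represented by an insertion of some $U(u,u')$ into $[\Gamma,\gamma]$, which lies in $\cU^m$.
\end{proof}

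\section{Complete relations in cohomology and Chow rings}

By Proposition \ref{artin}, each $R(\bb,\theta)$ is represented by an element of $\cS$, unique modulo $\cU$. Its insertions are also well defined modulo $\cU$.

\begin{theorem}\label{main}
For every flag variety $G/P$ and all $N$ and $\beta$, the map
$$\cS_{N,\beta}\to H^*(\Mb_{0,N}(G/P,\beta))$$
is surjective. Its kernel is spanned by the insertions, at all vertices of all decorated trees, of the following elements:
\begin{enumerate}
\item the universal relations $U(u,u')$;
\item the Bott--Samelson classes $R(\bb,\theta)$, for $\bb$ descending and non-effective;
\item the classes $\tau(f)$, for $f\in S^W$ homogeneous of positive degree.
\end{enumerate}
With the product \eqref{product}, this presents both the cohomology ring and the Chow ring. Without (3), it presents the $G$-equivariant cohomology ring.
\end{theorem}

\begin{proof}
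Write $\Mb=\Mb_{0,N}(G/P,\beta)$.

\textbf{Part I: Equivariant cohomology.} The cohomology of $\Mb$ and that of the classifying stack of $G$ are pure, so the Leray spectral sequence degenerates. Thus $H_G^*(\Mb)$ is pure and free over $S^W$. By \eqref{open} and \eqref{excision} we have an exact sequence
$$\sA(\Theta)\to\sA(\fB)\to H_G^*(\Mb)\to0.$$
The insertion of a class (2) into $[\Gamma,\gamma]$ is the image of
\begin{equation}\label{inserted}
\xi_{\Gamma*}\big(\gamma\cap\pr_v^*R(\bb,\theta)\big)\in\sA(\Theta\cap\fB^m),
\end{equation}
where $m$ is the number of edges of $\Gamma$. By Proposition \ref{artin}, it suffices to show that these classes span $\sA(\Theta)$.

A $G$-bundle on a tree of rational curves is trivial if and only if it is trivial on each component. Let $\Theta_{\Gamma,v}\subset\fB_\Gamma^\circ$ be the preimage of the locus $\Theta_v^\circ\subset\fB_v^\circ$. It is empty when $\beta_v=0$. Taking all trees with $m$ edges, we get a finite surjective map
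$$\bigsqcup_{\Gamma,v}\Theta_{\Gamma,v}\to\Theta\cap(\fB^m\setminus\fB^{m+1}).$$
By Proposition \ref{descent} and Lemma \ref{strata}(ii), the classes $\gamma\cap\pr_v^*R(\bb,\theta)$ restrict to a spanning set of $\sA(\Theta_{\Gamma,v})$. So the classes \eqref{inserted} restrict to a spanning set of the group $\sA$ of the target. Descending induction on $m$, with \eqref{excision}, shows that they span $\sA(\Theta)$.

\textbf{Part II: Ordinary cohomology and Chow rings.} By the degeneration above, $H^*(\Mb)$ is the quotient of $H_G^*(\Mb)$ by the ideal generated by the invariants $f$ of positive degree. Over $[\Mb/G]$ the universal $G$-bundle is pulled back from the base, so $\tau_v(f)=f$ at each vertex of each tree. This ideal is therefore spanned by the insertions of (3).

The cycle class map of $\Mb$ is an isomorphism, by Oprea's Bia{\l}ynicki-Birula argument (\cite[\S2]{O3}; see also the introduction of \cite{O1}). Indeed, that argument reduces the statement to the torus fixed loci, which are finite quotients of products of spaces $\Mb_{0,m}$.
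\end{proof}

\subsection*{The case $P=B$.} Here $\beta_0=\beta$, and there are finitely many descending chains. We write their classes as sums of trees.

Fix a chain $\bb$ and variables $t_1,\dots,t_\ell$. For $x\in\{0,1\}^\ell$ and a weight $\lambda$, define linear forms in $S[t_1,\dots,t_\ell]$ by $\lambda_0(x)=\lambda$ and
$$a_k(x)=(\alpha_{j_k})_{k-1}(x)+t_k,\qquad\lambda_k(x)=\lambda_{k-1}(x)-x_k\la\lambda,\alpha_{j_k}^\vee\ra a_k(x).$$
Put $w_k(x)=(-1)^{x_k}a_k(x)$ and $w(x)=\prod_kw_k(x)$.

Consider trees $\Upsilon$ with legs $N$, with labels $x_v\in\{0,1\}^\ell$ and $\delta_v\in\Lambda^+$ at the vertices, and with integers $d_e\geq1$ on the edges. We require that the labels $x,y$ at the ends of an edge $e$ differ in exactly one coordinate, say the $i$-th. The half-edge $h$ of $e$ at $x$ has the weight $\nu_h=w_i(x)/d_e$. For a function $g$ on $\{0,1\}^\ell$, put $\int_eg=(g(x)-g(y))/\nu_h$. We also require
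$$\sum_v\la\lambda_k(x_v),\delta_v\ra+\sum_e\int_e\lambda_k=\la\lambda,\beta_k\ra\qquad\text{for all }\lambda\text{ and }0\leq k\leq\ell,$$
where the $t_i$ pair to zero with $\Lambda$. There are finitely many such trees.

A vertex is \emph{unstable} if $\delta_v=0$ and it has at most two half-edges and legs. Add a leg to each unstable vertex of valence one, and then erase all unstable vertices, which now have valence two. This gives a stable tree $\Upsilon^{st}$. Let $\pi_\Upsilon$ be the map which forgets the added legs. It is a composite of universal curves, and acts on decorated trees by the usual rules (\cite{GP2}, \cite{bae}).

With $m_k=\int_ew_k\in\ZZ$, the factor of an edge is
$$V_e=\frac1{d_e}\prod_{k=1}^\ell\frac{\prod_{m_k<b<0}(w_k(x)-b\nu_h)}{\prod'_{0\leq b\leq m_k}(w_k(x)-b\nu_h)},$$
where the prime omits the one factor which is zero. The factor of a vertex is
$$V_v=\begin{cases}
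\displaystyle\prod_k\mathbf e_v(w_k(x_v))^{-1}\prod_{h}\frac{w(x_v)}{\nu_h-\psi_h}&v\text{ stable, with half-edges }h,\\[2ex]
w(x_v)/(\nu_h+\nu_{h'})&v\text{ unstable, with half-edges }h,h',\\
1&v\text{ unstable, with a half-edge and a leg},\\
\nu_h&v\text{ unstable, with only a half-edge }h.
\end{cases}$$
Outside $\mathbf e_v$, elements of $S$ are evaluated at the corresponding edge or leg of $\Upsilon^{st}$. For a weight $\mu$ and a nonzero linear form $t$ in the $t_i$, the class $\mathbf e_v(\mu+t)$ is the equivariant Euler class of $R\pi_*E(\mu)$, inserted at $v$:
$$\mathbf e_v(\mu+t)=t^{\la\mu,\delta_v\ra+1}\exp\sum_{i\geq1}(-1)^{i-1}(i-1)!\,\frac{\ch_i}{t^i}.$$
By Grothendieck--Riemann--Roch \cite{mumford}, with Bernoulli numbers $\mathsf B_{2i}$,
$$\ch=\kappa\Big(\frac{\omega\, e^\mu}{e^\omega-1}\Big)+\frac12\sum_\Delta\Big[\Delta,\ \ev_h(e^\mu)\sum_{i\geq1}\frac{\mathsf B_{2i}}{(2i)!}\,\frac{\psi_h^{2i-1}+\psi_{h'}^{2i-1}}{\psi_h+\psi_{h'}}\Big].$$
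Finally, $\theta_\Upsilon$ is obtained from $\theta$ by the substitution
$$\kappa_k(\lambda\mu)\mapsto\sum_{v\text{ stable}}\kappa_v\big(\lambda_k(x_v)\mu_k(x_v)\big)+\sum_e\int_e\lambda_k\mu_k.$$
All fractions are expanded as series of decorated trees with coefficients in $\QQ(t_1,\dots,t_\ell)$.

\begin{proposition}\label{formula}
Let $P=B$ and $\beta\neq0$. Modulo $\cU$, the sum
$$\sum_\Upsilon\frac1{|\Aut\Upsilon|}\,\pi_{\Upsilon*}\Big[\Upsilon^{st},\ \theta_\Upsilon\prod_eV_e\prod_vV_v\Big]$$
is a polynomial in $t_1,\dots,t_\ell$, and its constant term is $R(\bb,\theta)$.
\end{proposition}

\begin{proof}
Conjugation by a suitable cocharacter extends to homomorphisms $\varphi_z:B\to B$, for $z\in\mathbb A^1$, such that $\varphi_1$ is the identity and $\varphi_0$ is the projection to $T$. In the definition of the Bott--Samelson bundle, let $E_k$ be a reduction of $(\varphi_{z*}E_{k-1})\times^BP_{j_k}$. This gives a smooth projective family over $\cC\times\mathbb A^1$, carrying the bundles $E_k$. By deformation invariance of the virtual class, we may compute $R(\bb,\theta)$ at $z=0$.

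There the $k$-th stage is the projective completion of the line bundle $E_{k-1}(\alpha_{j_k})$. If $D_k$ is its section at infinity, then
$$E_k(\lambda)=E_{k-1}(\lambda)\otimes\cO\big(\la\lambda,\alpha_{j_k}^\vee\ra D_k\big).$$
Let the $k$-th factor of $\mathbb G_m^\ell$ scale that line bundle, and linearize the $E_k(\lambda)$ by this formula. The fixed sections are indexed by $x\in\{0,1\}^\ell$, with $x_k=1$ on $D_k$. On the section $x$, the class of $E_k(\lambda)$ is $\lambda_k(x)$ and the vertical tangent weights are the $w_k(x)$. Their parts in the $t_i$ are linearly independent. So the invariant curves in a fiber are the edges of the cube, and all the denominators above are invertible.

The torus acts trivially on the base. The components of the fixed locus in the stack of stable sections correspond to the trees $\Upsilon$. A vertex is a connected component of the preimage of the section $x_v$, on which $E$ has degree $\delta_v$. An edge is a cover of degree $d_e$ of an invariant vertical curve, totally ramified at its ends. Such a component is smooth. Up to a group of order $|\Aut\Upsilon|\prod d_e$ it is $\fB_{\Upsilon^{st}}$, and it maps to $\fB$ by $\pi_\Upsilon\circ\xi_{\Upsilon^{st}}$.

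We apply virtual localization \cite{GP1}. The fixed part of the obstruction space is zero, and the deformations of $E$ are fixed. The normalization sequence splits $R\pi_*s^*T_Z$ into terms for edges, vertices and nodes. These give the products in $V_e$, the classes $\mathbf e_v^{-1}$ and the factors $w(x_v)$, respectively. Smoothings of nodes give $\nu_h-\psi_h$ and $\nu_h+\nu_{h'}$, and the automorphism at a free end gives $\nu_h$. The sum in the statement is thus the equivariant push-forward of $\theta\cap[\fZ_\bb]^{vir}$. It lies in $\sA(\fB)[t_1,\dots,t_\ell]$ and specializes to $R(\bb,\theta)$.
\end{proof}

\subsection*{The case of a general parabolic subgroup.} Every effective $\beta\in H_2(G/P,\ZZ)$ has a unique lift $\tilde\beta\in\Lambda$ with $\la\alpha,\tilde\beta\ra\in\{0,-1\}$ for all $\alpha\in\Phi_P^+$. A general map $\PP^1\to G/P$ of degree $\beta$ lifts to a map to $G/B$ of degree $\tilde\beta$ \cite{woodward}. So the projection
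$$q:\Mb_{0,N}(G/B,\tilde\beta)\to\Mb_{0,N}(G/P,\beta)$$
is surjective.

\begin{corollary}\label{parabolic}
The ring $H^*(\Mb_{0,N}(G/P,\beta))$ is spanned by the classes $[\Gamma,\gamma]$ in which $\gamma$ is a polynomial in the $\kappa_v(f)$ and $\ev_h(f)$, for $f\in S_P$. The map $q^*$ is injective, and sends such a class to
$$\sum_{\tilde\Gamma}[\tilde\Gamma,\gamma],$$
the sum over all lifts $\tilde\beta_v\in\Lambda^+$ of the degrees $\beta_v$ with $\sum\tilde\beta_v=\tilde\beta$. In particular, a combination of these classes vanishes if and only if its image lies in the span of the explicit relations for $G/B$ given by Theorem \ref{main} and Proposition \ref{formula}.
\end{corollary}

\begin{proof}
These decorations generate $\cK_v$. This follows from \eqref{eliminate} if $\beta_v\neq0$, and from $\tau(f)=\ev_h(f)$ if $\beta_v=0$. Descending induction on the number of edges gives the first statement. The map $q^*$ is injective because $q$ is a surjective map of smooth proper stacks with projective coarse spaces.

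The smoothing parameter of a node pulls back under $q$ to the product of the parameters of the nodes in the chain above it. The boundary has normal crossings, so the base change of $\xi_\Gamma$ by $q$ is reduced and of the expected dimension. Its normalization chooses one node in each chain, and is the disjoint union of the spaces attached to the trees $\tilde\Gamma$. The classes $\kappa_v(f)$ and $\ev_h(f)$ are not changed by contracting components which map to a point of $G/P$.
\end{proof}

We return to $G/B$ and compare Theorem \ref{main} with the relations induced by the cohomology of the target. Equivariantly, those say that $\kappa$ is linear over $S^W$.

\begin{theorem}\label{torsion}
Let $P=B$. Let $\mathcal Q$ be the quotient of the $S^W$-module $\cS\otimes S^W$ by $\cU\otimes S^W$ and by the insertions of
$$\kappa(fu)\otimes1-\kappa(u)\otimes f,\qquad f\in S^W,\ u\in\cO_{N(v)}.$$
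Then $H_G^*(\Mb_{0,N}(G/B,\beta))$ is the quotient of $\mathcal Q$ by its torsion submodule.
\end{theorem}

\begin{proof}
The module $\mathcal Q$ surjects onto $H_G^*(\Mb)$, which is free of rank $\dim H^*(\Mb^T)$. Let $F$ be the fraction field of a second copy of $S$. It suffices to bound the dimension of $\mathcal Q\otimes_{S^W}F$ by this rank.

Let $\cK_v'$ be the quotient of $\cK_v\otimes F$ by the new relations. Over $\cK'_v$, the restriction of \eqref{phi} to $S$ factors through $S\otimes_{S^W}F$. This is the algebra of $F$-valued functions on the set $W$ of fixed points of $G/B$. If $\beta_v=0$, it surjects onto $\cK_v'$.

Suppose $\beta_v\neq0$. A homomorphism from a product of copies of $F$ to the dual numbers over a field has its image in that field. Since $\kappa(\lambda)$ is a nonzero constant for some $\lambda$, the element $c$ lies in no maximal ideal of $\cK_v'$. In particular $\cK_v'=0$ when $|N(v)|\geq3$.

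When $|N(v)|=1,2$, put $\zeta=-\psi_i/2$ for some $i$. When $N(v)$ is empty, adjoin a square root $\zeta$ of $c$. The resulting algebra is generated by the images of $S$ under the two homomorphisms $\tau\pm\zeta\kappa$. It is thus the algebra of functions on a set of pairs $(y,y')\in W^2$, each satisfying
$$y\lambda-y'\lambda=2\zeta\la\lambda,\beta_v\ra\quad\text{for all }\lambda,\qquad\zeta\neq0.$$
The element $y^{-1}y'$ is not the identity, and it fixes the hyperplane $\beta_v^\perp$ pointwise. So it is the reflection in a positive root $\alpha$, and $\beta_v=d\alpha^\vee$ with $d\geq1$. Hence $\cK_v'$ is spanned by idempotents indexed by the $T$-fixed pointed maps of degree $\beta_v$ with irreducible domain. The classes $\ev_i$ record the images of the marked points.

Filter $\mathcal Q\otimes_{S^W} F$ by the number of edges. By the above and the edge relations, the associated graded space is spanned by symbols indexed by the boundary strata of $\Mb^T$, including the open ones. The components of $\Mb^T$ are finite quotients of products of spaces $\Mb_{0,m}$. The insertions of \eqref{wdvv} at vertices of degree zero impose on these symbols all the linear relations which hold among the classes of the strata \cite{KM}. This gives the bound.
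\end{proof}

We end with a small case in which a Bott--Samelson relation is needed.

\begin{example}\label{G2}
Let $G$ be of type $G_2$, with $\la\alpha_1,\alpha_2^\vee\ra=-1$ and $\la\alpha_2,\alpha_1^\vee\ra=-3$, and let $I_2,I_6$ generate $S^W$. Take $P=B$, no marked points, and $\beta=2\alpha_1^\vee+\alpha_2^\vee$. We compute the ring modulo the trees with at least one edge. It is a quotient of $\cK_v=\QQ[z_1,z_2,c]$, where $z_i=\tau(\alpha_i)$.

Since $\la\alpha_1,\beta\ra=3$ and $\la\alpha_2,\beta\ra=-4$, there are two descending non-effective chains:
$$(\beta,\ \alpha_2^\vee,\ -\alpha_2^\vee)\qquad\text{and}\qquad(\beta,\ \alpha_2^\vee-\alpha_1^\vee).$$
For $\theta=1$ their classes have codimensions $1$ and $2$. Other $\theta$ give nothing new. Indeed, $\kappa_k(\alpha_{j_k}^2)=\kappa_{k-1}(\alpha_{j_k}^2)$, and $\tau_k(\lambda)=\tau_{k-1}(\lambda)$ for the characters of $P_{j_k}$. As no $\la\alpha_{j_k},\beta_k\ra$ is zero, every $\tau_k(\lambda)$ on $\fZ^\circ_\bb$ is pulled back from $\fB^\circ$.

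The class $\kappa(I_2)$ is a relation, and it is a nonzero multiple of $6z_1+z_2$. By Theorem \ref{main}, so is the class of the first chain. For the second chain, Proposition \ref{formula} has a single term away from the boundary. It gives
$$c_2\big(R^1\pi_*E(-\alpha_1)\big)=z_1^2-c.$$
The equivariant ring modulo the boundary is therefore $\QQ[z_1]$. In it $\tau(I_2)$ is a nonzero multiple of $z_1^2$, so the ordinary ring modulo the boundary is $\QQ[z_1]/(z_1^2)$.

The relations induced by $H^*(G/B)$ generate the ideal of $\kappa(I_2)$, $\tau(I_2)$, $\kappa(I_6)$ and $\tau(I_6)$ in $\cK_v$. These have degrees $1,2,5,6$, and leave a nonzero class in codimension two. So they do not imply $z_1^2=c$.

As a check, the theorem predicts that $\kappa(I_6)$ vanishes in $\QQ[z_1]$. At $z_1=\zeta=1$, the homomorphisms $\tau\pm\zeta\kappa$ send $(\alpha_1,\alpha_2)$ to $(4,-10)$ and to $(-2,-2)$. The reflection in $\alpha_1$ takes the first point to $(-4,2)$, and the reflection in $\alpha_2$ takes this to the second. Every invariant thus has the same value at both points, as required.
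\end{example}

\end{document}
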